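\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}
\def\ii{{\mathrm i}}
\def\cal{\mathcal}

\title[Speed of Laplacian Random Walks]{On the Absence of a Ballistic Phase for Planar Laplacian Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Laplacian-$b$ random walk on $\Z^2$. This self-avoiding path moves to a neighbor of its tip with a probability proportional to the $b$th power of the harmonic function vanishing on its past. For $b=1$ it is the loop-erased random walk. A large value of $b$ favors straight motion, which raises the question of whether the walk can have a positive speed. We prove that it cannot: for every real $b$ and every $\eps>0$, the probability of covering a distance $\eps n$ in $n$ steps is exponentially small in $n$. The main point is that, in a hypothetical ballistic regime, a right-angle turn created at the lattice scale would survive up to large scales too often. The proof uses a boundary Harnack estimate with exponent $1/2$ at the tip of an arbitrary lattice path, a block coupling, and a change of measure on each dyadic time scale.
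\end{abstract}

\maketitle

\hrule
\tableofcontents
\hrule

\section{Introduction}
Laplacian growth describes patterns whose boundary advances at a rate set by a harmonic field. An electric discharge in an insulator is a standard example. In the {\em dielectric breakdown model} of Niemeyer et al.~\cite{NPW}, the discharge is a subset of $\Z^2$ held at potential zero, and a neighboring site is added at a rate given by a power of its potential. Lyklema et al.~\cite{LEP} introduced in 1986 the version without branching, in which only the last site can grow. It is a random self-avoiding path $(\gamma_n)$ with transitions
\begin{equation}\label{rule}
\P(\gamma_{n+1}=y\mid\gamma_0,\ldots,\gamma_n)=\frac{u_n(y)^b}{\sum_{y'}u_n(y')^b}.
\end{equation}
The function $u_n$ vanishes on $\{\gamma_0,\ldots,\gamma_n\}$, is harmonic elsewhere and grows logarithmically at infinity. The sites $y$, $y'$ range over the neighbors of $\gamma_n$ at which $u_n$ is positive, and $b$ is a real parameter. This process is the {\em Laplacian-$b$ random walk}.

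\subsection*{The Ballisticity Problem}
For $b=1$ the path has the law of a loop-erased random walk, see Lawler~\cite{L87}. It needs about $R^{5/4}$ steps to reach distance $R$ and it converges to ${\rm SLE}_2$, see Kenyon~\cite{Kenyon} and Lawler et al.~\cite{LSW}. For $b=0$ the walk chooses uniformly among the steps that do not trap it. For the other values of $b$ we are not aware of any improvement on the order of the trivial bound $|\gamma_n|\le n$.

Lawler~\cite{L06} gave a heuristic argument for convergence to ${\rm SLE}_\kappa$ with $\kappa=6/(2b+1)$. These curves have dimension greater than one, see Beffara~\cite{Beffara}, so the prediction is that the speed is zero for every finite $b$. There is a reason to doubt it when $b$ is large. At the end of a straight segment the potential is highest straight ahead, and the walk may lock onto a direction of the lattice. Kozma and Yadin~\cite{KY} proved that the SLE prediction does fail for $b=\infty$, where the scaling limit depends on the lattice. The problem considered here is to decide whether a ballistic phase exists for some finite $b$.

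\subsection*{Long Memory vs Rare Events}
When $b$ is finite, a turn of any fixed size has a positive probability. If the rule~\eqref{rule} had a finite range, such rare events would erase the direction of motion. But $u_n$ depends on the whole past. At $n$ steps from a right-angle turn, the old part of the path can still bias the transitions by an amount of order $1/\sqrt n$. The squares of these biases are not summable, and a direct change of measure only shows that the new direction survives for $L$ steps with probability at least $L^{-C(b)}$. There are $L$ instants at which the turn may start, so an exponent smaller than $1$ is needed.

\subsection*{The Main Results}
We prove that there is no ballistic phase. For every $b\in\R$ and $\eps>0$ there is a constant $K$ such that
\begin{equation}\label{main}
\P(|\gamma_n|\ge\eps n)\le Ke^{-n/K},\qquad n\ge1.
\end{equation}
In particular $|\gamma_n|/n$ converges almost surely to $0$. The same bound holds for the walk in any domain and with any target, as long as it stays away from the boundary. See Theorem~\ref{TheoMain} and Corollary~\ref{Cor}.

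If~\eqref{main} fails, a limiting procedure gives a stationary ergodic version of the walk with a velocity $v\ne0$, called a {\em ballistic state}. Such a state is ruled out in three steps.
\begin{enumerate}
\item[1.] The influence on a transition of the steps older than $n$ is $O(1/\sqrt n)$, whatever the shape of the path near its tip. It is $o(1/\sqrt n)$ when the two pasts being compared have the same velocity.
\item[2.] The second estimate implies that a ballistic state forgets its past: after $T$ steps, the next $T$ steps are almost independent of it.
\item[3.] After a turn, the bias due to the old direction gives a density bounded in $L^2$ on each dyadic time interval. By the mixing property these densities do not accumulate, and the turn survives for $L$ steps with a probability at least of order $1/\sqrt L$. This is incompatible with the law of large numbers.
\end{enumerate}

\medskip
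\noindent{\bf Remarks}
\begin{enumerate}
\item[(i)] The argument needs the exact order $1/\sqrt n$ in the first step, with a constant uniform over the local geometry. This is the most technical estimate of the paper, see Proposition~\ref{BH}.
\item[(ii)] The constant $K$ is obtained by compactness. We do not prove a bound of the form $|\gamma_n|\le n^{1-c}$, nor any statement on the scaling limit.
\item[(iii)] The proof uses the fact that growth takes place at a single tip. It does not cover the dielectric breakdown model.
\end{enumerate}

\subsection*{Literature}
For the uniform self-avoiding walk, the analogue of~\eqref{main} is the theorem of Duminil-Copin and Hammond~\cite{DH}. Quantitative versions are due to Krachun and Panagiotis~\cite{KP} and Arik\"ok et al.~\cite{APPP}. As in~\cite{DH}, we contradict the existence of an ergodic ballistic measure by means of a symmetry of the lattice. In that model the weight of a path depends only on its length, whereas here a rotation of a part of the path changes all the subsequent transitions. For models with branching, Kesten~\cite{Kesten} bounded the growth of diffusion limited aggregation, and Losev and Smirnov~\cite{LS} treated the planar dielectric breakdown model with exponent in $[0,2)$. See Benjamini and Kozma~\cite{BK} for conjectures on Laplacian-$b$ walks in high dimension, and Pisapia et al.~\cite{PSW} for a recent field-theoretic approach.

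The steps of the walk form a chain with complete connections. For such chains with positive transitions, Johansson et al.~\cite{JOP} proved that the stationary law is unique when the variations are $o(1/\sqrt n)$. Berger et al.~\cite{BHS} showed that uniqueness may fail for variations in $\ell^{2+\eps}$. Our coupling along blocks of geometrically increasing lengths is taken from~\cite{JOP}. It has to be adapted, since some transitions are forbidden and the bound $o(1/\sqrt n)$ holds only along typical paths.

Estimates for discrete harmonic functions which are uniform over simply connected domains can be found in Kozdron and Lawler~\cite{KL}, Chelkak~\cite{Chelkak}, and Chelkak and Wan~\cite{CW}. The last reference contains a boundary Harnack principle with a non-explicit exponent. Our approximation and crossing lemmas are of the same type. The exponent $1/2$ comes from an iteration over scales in the manner of Campanato, as used in homogenization by Avellaneda and Lin~\cite{AL}.

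\subsection*{Outline of the Paper}
The model and the notation are given in Section~\ref{SecModel}. Section~\ref{SecMem} estimates the dependence of the transitions on the remote past. The mixing property is proved in Section~\ref{SecMix}. Section~\ref{SecTurn} studies the survival of a turn and concludes with Theorems~\ref{TheoNo} and~\ref{TheoMain}. The appendix contains the proof of the boundary Harnack estimate.

\section{Stochastic Model}\label{SecModel}
The parameter $b\in\R$ is fixed and $\Z^2$ is viewed as a subset of the complex plane. A {\em step} is an element of $\{\pm1,\pm\ii\}$ and a {\em word} is a finite sequence of steps. A {\em path} is a self-avoiding nearest-neighbor path, and its {\em tip} is its last site. A function on $\Z^2$ is harmonic at a site if it has the mean value property there. The letter $C$ denotes constants which may change from line to line. We use freely the discrete Harnack, gradient and Beurling estimates, see Lawler and Limic~\cite{LL}.

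\subsection*{Transition Probabilities}
Let $A$ be a path with tip $x$, and let $g\ge0$ be a function which vanishes on $A$ and is positive at some neighbor of $x$. We denote by $p_g$ the distribution on the steps $s$ with $g(x+s)>0$ which is proportional to $g(x+s)^b$.

A {\em Laplacian-$b$ walk in $\Lambda\subset\Z^2$} is a random path with $\gamma_0=0$, stopped when it leaves $\Lambda$, whose step from $\gamma_k$ has conditional law $p_{g_k}$. Here $g_k$ is any function as above, determined by $\gamma[0,k]$ and harmonic on $\Lambda\setminus\gamma[0,k]$. There are two classical examples.
\begin{enumerate}
\item {\sc Point target.} The domain is $\Z^2\setminus\{x\}$ and $g_k(z)$ is the probability that a simple random walk from $z$ hits $x$ before $\gamma[0,k]$.
\item {\sc Whole plane.} The domain is $\Z^2$ and $g_k=u_{\gamma[0,k]}$, where, for a finite set $A$ containing $0$,
\begin{equation}\label{uA}
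u_A(z)=\sum_{x\in A}{\rm hm}_A(x)\,[a(z-x)-a(x)].
\end{equation}
Here ${\rm hm}_A$ is the harmonic measure from infinity and $a$ is the potential kernel, $a(x)=(2/\pi)\log|x|+{\rm const}+O(|x|^{-2})$. The function $u_A$ is harmonic off $A$, positive on the infinite component of $\Z^2\setminus A$ and zero elsewhere. See Chapter~6 of~\cite{LL}.
\end{enumerate}
A neighbor of the tip of a finite path $A$, or the step leading to it, is {\em admissible} if it belongs to the infinite component of $\Z^2\setminus A$. The path is {\em untrapped} if it has an admissible step, and we then write $p_A$ for $p_{u_A}$.

\begin{lemma}\label{ell}
If $s$ is admissible for $A$, then $p_A(s)\ge q:=4^{-6|b|-1}$.
\end{lemma}
\begin{proof}
We may assume that $A$ has at least one step. Consider the cycle formed by the eight sites around the tip $x$. Suppose that two neighbors $y,y'\notin A$ of $x$ are separated on this cycle by two sites $z$, $z'$ of $A$. The part of $A$ between $z$ and $z'$ and the segments $[z,x]$, $[x,z']$ form a Jordan curve which separates $y$ from $y'$. A lattice path avoiding $A$ cannot cross it, so $y$ and $y'$ are not both admissible. Two admissible neighbors are therefore joined by at most six steps outside $A$. Each of these steps changes $u_A$ by a factor at most $4$.
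\end{proof}

\subsection*{Directed Paths}
From now on a finite or left-infinite path is translated so that its tip is $0$, and $x_j$ denotes its position $j$ steps before the tip. For $c\in(0,1/2]$, the path is {\em $(c,n)$-directed} if there is a unit vector $e$ such that
\begin{equation}\label{dir}
x_j\cdot e\le-cj\quad\text{ for all }j\ge cn/4\text{ for which $x_j$ is defined}.
\end{equation}
It is then $(c,m)$-directed for all $m\ge n$. No condition is imposed on the most recent steps.

\section{The Memory of the Walk}\label{SecMem}
In this section we compare the transitions of two paths which end with the same word. The comparison is made in conformal coordinates attached to the common part. Constants may depend on $b$ and $c$.

Let $W$ be a finite path with diameter $R$, viewed as a polygonal arc, and let $D$ be its complement in the Riemann sphere. Let $\varphi=X+\ii Y$ be the conformal map from $D$ onto the upper half-plane which sends $\infty$ to $\ii$ and the tip to $0$. For $r\le1/2$ we set
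\[
U_r=\{z\in D:|\varphi(z)|<r\},\qquad\|h\|_r=\max\{|h(z)|:z\in U_r\cap\Z^2\},
\]
and we denote by $z_r$ a site closest to $\varphi^{-1}(\ii r)$. By the distortion theorem, $U_{1/2}$ lies within distance $CR$ of the tip. A function on $\Z^2$ is said to be {\em harmonic in $U_r$} if it vanishes on $W$ and is harmonic at each site of $U_r$.

\begin{prop}[Boundary Harnack Estimate]\label{BH}
For $\rho\in(0,1/100]$ there is a constant $C$ such that the following holds for every path $W$ with $R\ge C$. Let $g\ge0$ and $h$ be harmonic in $U_{20\rho}$, with $g$ positive at some neighbor of the tip. Then $0<\|g\|_{2\rho}\le Cg(z_\rho)$, the neighbors of the tip at which $g$ is positive are the admissible ones, and, for two such neighbors,
\begin{equation}\label{eqBH}
\left|\frac{h(y)}{g(y)}-\frac{h(y')}{g(y')}\right|\le\frac{C}{\sqrt R}\,\frac{\|h\|_{2\rho}}{g(z_\rho)}.
\end{equation}
\end{prop}
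\begin{proof}
See Appendix~\ref{App}.
\end{proof}

The next lemma shows that the old part of a directed path is far from the tip in these coordinates.

\begin{lemma}\label{far}
There is $\rho=\rho(c)\in(0,1/100]$ with the following property for $n$ large. If $A$ is a finite $(c,n)$-directed path with at least $2n/c$ steps and $W$ consists of its last $n$ steps, then $U_{20\rho}$ contains no site of $A$.
\end{lemma}
\begin{proof}
Let $\sigma_t$ be the crosscut $\{|\varphi|=t\}$ of $D$ and $|\sigma_t|$ its length. The Cauchy--Schwarz inequality gives
\[
\int_{20\rho}^{1/2}\frac{|\sigma_t|^2}{\pi t}\,dt\le{\rm area}(U_{1/2})\le Cn^2.
\]
For $\rho$ small there is thus some $t\in[20\rho,1/2]$ with $|\sigma_t|\le c^2n/8$.

Assume that $\sigma_t$ does not meet the disc $B(0,cn/2)$. Its endpoints are then at least $cn/2$ steps away from the tip along $W$. By~\eqref{dir}, the arc of $W$ between them lies in $\{z\cdot e\le-c^2n/4\}$. This arc and $\sigma_t$ form a Jordan curve contained in $\{z\cdot e\le-c^2n/8\}$. The curve surrounds $U_t$, the bounded component of $D\setminus\sigma_t$. This is impossible, since $0$ is in the closure of $U_t$.

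Hence $\sigma_t\subset B(0,cn)$. The arc $A\setminus W$ lies in $\{z\cdot e\le-cn\}$ and its first site satisfies $z\cdot e\le-2n$. It can be extended to infinity in the direction $-e$ without meeting $W$ or $\sigma_t$, so it does not meet $U_t$.
\end{proof}

Two distributions $p$, $p'$ on steps are {\em $h$-close} if they have the same support and $|\log(p/p')|\le h$ on it.

\begin{prop}\label{mem}
Let $A$ and $W$ be as in Lemma~\ref{far}, with $n$ large. Let $g\ge0$ vanish on $A$, be harmonic at the other sites within distance $Cn$ of the tip, and be positive at some neighbor of the tip. Then $W$ is untrapped, and $p_g$ and $p_W$ are $C/\sqrt n$-close.
\end{prop}
\begin{proof}
By Lemma~\ref{far}, $g$ is harmonic in $U_{20\rho}$, and $cn\le R\le n$. Proposition~\ref{BH} shows that the support of $p_g$ is the set of admissible steps of $W$. Let $g'\ge0$ be another function to which that proposition applies, and normalize so that $g(z_\rho)=g'(z_\rho)=1$. Set $f=g'/g$ and $\eta=C\|g-g'\|_{2\rho}/\sqrt n$. We apply~\eqref{eqBH} to $h=g'-g$, once with $g$ and once with $g'$, and get
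\[
|f(y)-f(y')|\le\eta,\qquad|1/f(y)-1/f(y')|\le\eta.
\]
The product of these inequalities gives $|\log(f(y)/f(y'))|\le\eta$. Consequently
\begin{equation}\label{close}
p_g\text{ and }p_{g'}\text{ are }C\|g-g'\|_{2\rho}/\sqrt n\text{-close}.
\end{equation}
Since $\|g\|_{2\rho}$ and $\|g'\|_{2\rho}$ are bounded, it remains to take for $g'$ a multiple of $u_W$.
\end{proof}

\subsection*{Infinite Pasts}
A {\em past} is a left-infinite path $\omega$ which is $(c,n)$-directed for some $c$ and $n$, and whose last $m$ steps form an untrapped path $\omega^m$ for every $m$. By Proposition~\ref{mem} the limit
\[
p(\omega,\cdot)=\lim_{m\to+\infty}p_{\omega^m}
\]
exists, and, for $n$ large,
\begin{equation}\label{var}
p(\omega,\cdot)\text{ and }p_{\omega^n}\text{ are $C/\sqrt n$-close if $\omega$ is $(c,n)$-directed}.
\end{equation}
If $p(\omega,s)>0$, the concatenation $\omega s$ is again a past. The kernel $p$ therefore defines a law $\P_\omega$ for the future steps $\xi_1,\xi_2,\ldots$, and $\P_\omega(w)$ denotes the probability that they begin with the word $w$. By Lemma~\ref{ell}, $p(\omega,s)\ge q$ whenever $s$ is the first step of an infinite self-avoiding continuation of $\omega$.

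\begin{prop}\label{mem2}
For $\eps>0$ there is $\delta>0$ with the following property. Let $n\ge1/\delta$ and let $\omega$, $\omega'$ be $(c,n)$-directed pasts with the same last $n$ steps. If, for some vector $v$, both satisfy $|x_j+jv|\le\delta n$ for all $j\le n/\delta$, then $p(\omega,\cdot)$ and $p(\omega',\cdot)$ are $\eps/\sqrt n$-close.
\end{prop}
\begin{proof}
Let $A$, $A'$ be truncations of the two pasts with more than $n/\delta+2n/c$ steps, and let $W$ consist of their last $n$ steps. Set $g=u_A/u_A(z_\rho)$ and $g'=u_{A'}/u_{A'}(z_\rho)$. By~\eqref{close} it is enough to prove that $\|g-g'\|_{2\rho}\to0$ along any sequence of such data with $\delta\to0$. We may assume that $v$ converges to some $v_\infty$, and~\eqref{dir} gives $|v_\infty|\ge c$.

Let $e$ be the vector of~\eqref{dir} for $A$. For $r\ge n$, let $y_r$ be a site closest to $re$. Each $x\in A$ satisfies $x\cdot e\le-c|x|$ or $|x|\le cn/4$, and in both cases $|y_r-x|\ge|x|+cr/2$. The expansion of the potential kernel gives, for $|z|\le r$,
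\[
a(z-x)-a(x)\le C\log\left(1+\frac{r}{1+|x|}\right)\le C^2[a(y_r-x)-a(x)].
\]
Hence $u_A(z)\le Cu_A(y_r)$ by~\eqref{uA}. By the Harnack inequality along the ray of direction $e$, the ratio $u_A(y_r)/u_A(y_n)$ is bounded in terms of $r/n$. The functions $u_A(n\,\cdot)/u_A(y_n)$ are thus locally uniformly bounded.

The sets $A/n$ converge locally to the half-line $-v_\infty\R_+$. By the gradient and Beurling estimates, a subsequence of these functions converges locally uniformly. The limit is continuous, non-negative and non-zero, vanishes on the half-line and is harmonic elsewhere. It is therefore a multiple of ${\rm Re}\sqrt{z/v_\infty}$.

The set $U_{2\rho}$ contains a disc of radius $n/C$ around $z_\rho$, and it contains no site of $A$. Hence $z_\rho/n$ stays bounded and away from the half-line. The same arguments apply to $A'$, so that, along a further subsequence, $g(n\,\cdot)$ and $g'(n\,\cdot)$ have the same limit. As $U_{2\rho}/n$ is bounded, the proposition is proved.
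\end{proof}

These one-step estimates will be used through the following lemma.

\begin{lemma}\label{lik}
Let $\omega$, $\omega'$ be pasts, ${\cal W}$ a set of words of length $n$, and $h_1,\ldots,h_n\le1$. Assume that $p(\omega w,\cdot)$ and $p(\omega'w,\cdot)$ are $h_{i+1}$-close whenever $w$ is a prefix of length $i<n$ of a word of ${\cal W}$ and $\P_\omega(w)\P_{\omega'}(w)>0$. Set $V_i=\sum_{k>i}h_k^2$. There is a positive $\P_\omega$-martingale $(Z_i)$, with $Z_0=1$, such that $\P_{\omega'}(w)=Z_n(w)\P_\omega(w)$ on ${\cal W}$ and
\[
\E_\omega\left((Z_n/Z_i-1)^2\mid\xi_1,\ldots,\xi_i\right)\le e^{CV_i}-1,\qquad\E_\omega|\log Z_n|\le C\left(\sqrt{V_0}+V_0\right).
\]
\end{lemma}
\begin{proof}
Let $Z_{i+1}/Z_i$ be the ratio of the two transition probabilities of $\xi_{i+1}$ if $\xi_1\cdots\xi_i$ is a prefix of a word of ${\cal W}$, and $1$ otherwise. This variable has conditional mean $1$ and conditional variance at most $Ch_{i+1}^2$, which gives the first bound. Its logarithm is bounded by $h_{i+1}$ and has conditional mean $O(h_{i+1}^2)$, which gives the second.
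\end{proof}

\section{Mixing of Ballistic States}\label{SecMix}
A {\em ballistic state} is a stationary ergodic law $\pi$ for a sequence of steps $(\xi_k,k\in\Z)$ such that $v=\E_\pi(\xi_1)$ is not $0$ and, almost surely, $\omega=(\xi_k,k\le0)$ is a past and
\[
\pi(\xi_1=s\mid\omega)=p(\omega,s).
\]
In this section we assume that such a state exists and prove that it is mixing in a strong sense. We fix a unit vector $e$ with $v\cdot e=2c>0$. The positions are denoted by $S_k$, with $S_0=0$ and $S_k-S_{k-1}=\xi_k$.

\subsection*{Good Pasts}
Almost surely $S_k\cdot e$ attains its minimum over $k\ge0$. By stationarity, the event
\[
{\cal R}=\{S_k\cdot e\ge0\text{ for all }k\ge0\}
\]
has a positive probability. Let $0<\eta<\pi({\cal R})/2$. The path is {\em straight at time $k$} if
\[
|S_{k+j}-S_k-jv|\le\psi(|j|)\quad\text{ for all }j\in\Z.
\]
By the ergodic theorem and Egorov's theorem, we can choose a non-decreasing unbounded function $\psi$, with $\psi(j)=o(j)$, for which this event has probability at least $1-\eta$.

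A {\em connector} of a past is a finite self-avoiding continuation whose last site has a strictly larger projection on $e$ than all the earlier sites. Almost surely the actual future begins with a connector, and a connector can be lengthened by steps $s$ with $s\cdot e>0$. There is therefore an integer $\ell$ such that
\[
G=\{\omega:|x_j+jv|\le\psi(j)\text{ for all }j,\text{ and $\omega$ has a connector of length }\ell\}
\]
has probability at least $1-2\eta$. We fix one such connector for each $\omega\in G$. The past $\omega$, its connector and any infinite path of ${\cal R}$ form a self-avoiding path. Each step of such a continuation thus has probability at least $q$.

\subsection*{Regular Blocks}
A path is {\em $n$-regular at time $k$} if
\[
|S_{k+j}-S_k-jv|\le3\psi(|j|+n)\quad\text{ for all }-\infty<j\le n.
\]
This is a condition on the past at time $k$ together with a separate condition on the next $n$ steps. It holds if the path is straight at some time of $[k-n,k+n]$. Seen from any time of $[k,k+n]$, an $n$-regular path satisfies $|x_j+jv|\le6\psi(j+2n)$. For $n$ large it is then $(c,n)$-directed, and Proposition~\ref{mem2} applies with any given $\delta$.

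Hence there is a sequence $\eps_n\to0$ with the following property. Let $\omega$, $\omega'$ have the same last $n$ steps, and let ${\cal W}$ be the set of words $w$ of length $n$ for which $\omega w$ and $\omega'w$ are $n$-regular at time $0$. For $n$ large, Lemma~\ref{lik} applies and
\begin{equation}\label{block}
\E_\omega|Z_n-1|+\E_\omega|\log Z_n|\le\eps_n.
\end{equation}

\begin{prop}[Mixing]\label{mix}
Let $\beta_T(\omega)$ be the $\ell^1$-distance between the laws of $(\xi_{T+1},\ldots,\xi_{2T})$ under $\P_\omega$ and under $\pi$. Then $\E_\pi(\beta_T)\to0$ as $T\to+\infty$.
\end{prop}
\begin{proof}
Fix $N\ge\ell$ such that $\psi(N)\ge2\ell$ and~\eqref{block} holds for $n\ge N$. We take two independent pasts with law $\pi$ and construct their futures jointly. As long as one of the current pasts is not in $G$, the two copies make one independent step. When both are in $G$, an {\em attempt} begins.
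\begin{itemize}
\item The copies make $\ell+N$ steps independently. The attempt fails if their last $N$ steps are not the same.
\item They then make blocks of $N,2N,4N,\ldots$ steps, each block under a maximal coupling of the two conditional laws. The attempt fails at the end of the first block in which they differ.
\end{itemize}
After a failure the procedure starts again. Each copy always moves according to the conditional law given its own past, so each has law $\pi$. Before a block of length $n$ the copies have the same last $n$ steps. An attempt which fails in such a block has lasted $\ell+2n\le3n$ steps.

\medskip\noindent
{\em Survival of an attempt.} Let ${\cal E}$ be the event of being in ${\cal R}$ and straight at time $0$, so that $\pi({\cal E})>0$. For $n=2^iN$ and a reference path $(\xi_k)\in{\cal E}$, consider the outcome in which each copy follows its connector and then $\xi_1,\ldots,\xi_n$. The first $\ell+N$ steps have probability at least $q^{2(\ell+N)}$.

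At the start of the block of length $m$, the two copies and the reference path are $m$-regular, because $2\ell\le\psi(m)$. They also have the same last $m$ steps. Let $Z^{(m)}$ and $\widetilde Z^{(m)}$ be the densities of the two laws of the block with respect to that of the reference path, given by Lemma~\ref{lik}. A maximal coupling gives a word to both copies with the smaller of its two probabilities. The attempt therefore survives for $\ell+n$ steps with probability at least
\[
q^{2(\ell+N)}\,\E_\pi\left({\bf 1}_{\cal E}\prod_m\min\left(Z^{(m)},\widetilde Z^{(m)}\right)\right)\ge q^{2(\ell+N)}\pi({\cal E})\exp\left(-\frac{2}{\pi({\cal E})}\sum_m\eps_m\right),
\]
by Jensen's inequality and~\eqref{block}. Here $m$ ranges over $N,2N,\ldots,n/2$, so the last sum is $o(\log n)$. For $n$ large the probability is at least $1/\sqrt n$, uniformly over the two pasts in $G$.

Let ${\cal N}_H$ be the number of attempts begun in $[0,H]$. Attempts occupy disjoint time intervals, hence $\sqrt n\,\E({\cal N}_H)\le H+n$. Since $n$ can be taken arbitrarily large, $\E({\cal N}_H)=o(H)$.

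\medskip\noindent
{\em Time lost in failures.} Let $\tau$ be the starting time of the attempt in progress at time $H$, and $\tau=H$ if there is none. Fix $n_1\ge2N$. The interval $[0,\tau]$ is covered by four kinds of periods.
\begin{enumerate}
\item[a)] Steps made outside attempts. Their mean number is at most $4\eta H$.
\item[b)] Attempts which fail before any block of length at least $n_1$. They last at most $3n_1{\cal N}_H$ in total.
\item[c)] Attempts which fail in a block of length $n\ge n_1$ for which some copy is not $n$-regular. This copy is straight at no time of the block. The mean total duration of these attempts is thus at most $6\eta H$.
\item[d)] Attempts which fail in a block of length $n\ge n_1$ for which both copies are $n$-regular. By~\eqref{block}, this has conditional probability at most $\eps_n$ when the block starts. Such a block immediately follows one of length $n/2$, so the lengths of all such blocks started before $H$ add up to at most $2H$. The mean total duration is at most $6H\sup_{n\ge n_1}\eps_n$.
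\end{enumerate}
Letting $H$ and then $n_1$ go to infinity, we get $\limsup\E(\tau)/H\le10\eta$.

Take $H=8T$, with $T$ large, and assume that $\tau\le T/2$. The block in progress at time $H$ has a length $n$ with $\tau+\ell+2n\ge8T$, and the steps of the two copies agree on $(\tau+\ell,\tau+\ell+n]$. This interval contains $(T,2T]$. The second copy is independent of the initial past of the first one, hence $\E_\pi(\beta_T)\le2\P(\tau>T/2)$. By Markov's inequality $\limsup\E_\pi(\beta_T)\le320\eta$, and $\eta$ is arbitrarily small.
\end{proof}

\section{Nucleation and Survival of a Turn}\label{SecTurn}
\subsection{A Lower Bound for the Survival Probability}
Let $\pi$ be a ballistic state with velocity $v$. Its image $\pi'$ under the rotation by a right angle is a ballistic state with velocity $v'=\ii v$. We take $e=(v+v')/|v+v'|$, so that
\[
v\cdot e=v'\cdot e=2c,\qquad|v-v'|=4c,\qquad\text{with }c=|v|/\sqrt8.
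\]
We fix $\psi$, $\ell$ and $G$ for $\pi$ as in Section~\ref{SecMix}, with $\pi(G)>0$.

Let $\kappa>0$ and let $t_0$ be a power of $2$. A word of length $t=2^mt_0$ is a {\em turn} if its partial sums satisfy
\[
\max_{k\le u}|S_k-kv'|\le\kappa u\quad\text{ for }u=t_0,2t_0,\ldots,t.
\]

\begin{prop}[Survival of a Turn]\label{turn}
There are $\kappa<c/2$ and $t_0$ such that, for all $\omega\in G$ and $m\ge0$,
\[
\P_\omega(\text{the first $2^mt_0$ steps form a turn})\ge q^{t_0}(3/4)^m.
\]
\end{prop}
\begin{proof}
Let ${\cal E}'$ be the event ${\cal E}$ of the previous proof, defined for $\pi'$ with some function $\psi'$, and let $\Gamma=2/\pi'({\cal E}')$. We will choose a small power $\delta\le1/8$ of $2$, set $\kappa=c^2\delta/32$, and finally take $t_0$ large. The {\em window} of a word of length $t$ is formed by its last $\delta t$ steps.

For $t=2^mt_0$ we construct by induction a probability $\mu_t$ on turns of length $t$ such that
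\begin{equation}\label{ind}
\begin{cases}
\P_\omega(w)\ge q^{t_0}(3/4)^m\mu_t(w)\text{ for every word $w$ of length $t$},\\
\text{the law of the window under $\mu_t$ is at most $\Gamma$ times its law under $\pi'$}.
\end{cases}
\end{equation}
For $m=0$, take the connector of $\omega$ followed by $t_0-\ell$ steps drawn from $\pi'(\cdot\mid{\cal E}')$. This word is a turn as soon as $2\ell+\psi'(t_0)\le\kappa t_0$, and each of its steps has probability at least $q$. Hence~\eqref{ind} holds.

Assume that $\mu_t$ has been constructed. Draw $w$ from $\mu_t$. Draw a past $\widetilde\omega$ from $\pi'$ conditioned to end with the window of $w$, and then a word $w'$ of length $t$ from $\P_{\widetilde\omega}$. Let $Q$ be the joint law. By~\eqref{ind}, the law of $\widetilde\omega w'$ is at most $\Gamma\pi'$. Let ${\cal G}$ be the event that the positions of this path, with time $0$ at the tip of $\widetilde\omega$, satisfy
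\[
|\widetilde S_j-jv'|\le\kappa\max(|j|,t)\quad\text{ for all }-\infty<j\le t.
\]
By the ergodic theorem, $Q({\cal G}^c)\le\Gamma\pi'({\cal G}^c)$ tends to $0$ as $t\to+\infty$. On ${\cal G}$ the word $ww'$ is a turn.

\medskip\noindent
{\em Change of measure.} On ${\cal G}$, stop the two paths $\omega ww'$ and $\widetilde\omega w'$ at any step of $w'$. For $j\ge c\delta t/4$ they satisfy, respectively,
\[
-x_j\cdot e\ge2cj-4\kappa t-\psi(j)\quad\text{ and }\quad-x_j\cdot e\ge2cj-2\kappa t-\kappa j.
\]
Since $4\kappa t\le cj/2$, both are $(c,\delta t)$-directed when $t_0$ is large. They have the same last $\delta t$ steps, and the same last $t/2$ steps in the second half of $w'$. By~\eqref{var}, conditionally on $w$ and $\widetilde\omega$, Lemma~\ref{lik} applies to the pasts $\widetilde\omega$ and $\omega w$, with
\[
h_i=C/\sqrt{\delta t}\ \text{ for }i\le t/2,\qquad h_i=C/\sqrt t\ \text{ for }i>t/2.
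\]
The constant $C$ does not depend on $\delta$. With $t'=t-4\delta t$, the resulting martingale satisfies
\begin{equation}\label{Z}
\E_Q(Z_{t'}^2)\le\E_Q(Z_t^2)\le e^{C/\delta},\qquad\E_Q|Z_t-Z_{t'}|\le C\sqrt\delta.
\end{equation}
Let $\nu$ be the distribution of $ww'$ under the measure $Z_t{\bf 1}_{\cal G}\,Q$. It is carried by turns, and
\begin{equation}\label{dom}
\nu(ww')\le\mu_t(w)\P_{\omega w}(w').
\end{equation}

\medskip\noindent
{\em The new window.} The window of $ww'$ consists of the last $T=2\delta t$ steps of $w'$. It starts $T$ steps after time $t'$. Let $f$ and $f'$ be its distributions under $\nu$ and $\pi'$, and let $\omega^*$ be the past of $\widetilde\omega w'$ at time $t'$. Under $Q$, given $w$, $\widetilde\omega$ and the first $t'$ steps of $w'$, the remaining steps have law $\P_{\omega^*}$. With $\beta_T$ defined for $\pi'$, it follows that
\[
\|f-f'\|_{\ell^1}\le\E_Q(Z_t{\bf 1}_{{\cal G}^c})+\E_Q|Z_t-Z_{t'}|+\E_Q(Z_{t'}\beta_T(\omega^*)).
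\]
Since $\beta_T\le2$, Relation~\eqref{Z} and the Cauchy--Schwarz inequality bound the right-hand side by
\[
C\sqrt\delta+e^{C/\delta}\left(\sqrt{\Gamma\pi'({\cal G}^c)}+\sqrt{2\Gamma\E_{\pi'}(\beta_T)}\right).
\]
We choose $\delta$ so that the first term is at most $1/8$. By Proposition~\ref{mix} we can then choose $t_0$ so that the second one is at most $1/8$ for all $t\ge t_0$. These choices do not depend on $\omega$ or $m$.

Multiply $\nu$ by the function $\min(1,f'/f)$ of the window. The window then has the distribution $\min(f,f')$, whose mass is at least $3/4$. Let $\mu_{2t}$ be the normalized measure. Its window has a law at most $(4/3)f'\le\Gamma f'$, and $\nu\ge(3/4)\mu_{2t}$. With~\eqref{dom}, this gives~\eqref{ind} for $2t$. The proposition follows by summing the first line of~\eqref{ind} over all turns.
\end{proof}

\subsection{Limit Results}
\begin{theorem}\label{TheoNo}
For every $b\in\R$, there is no ballistic state.
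\end{theorem}
\begin{proof}
Assume that there is one, and keep the notation above. For $L=2^mt_0$, let ${\cal B}_k$ be the event that the past at time $k$ is in $G$ and that the next $L$ steps form a turn. If ${\cal B}_k$ and ${\cal B}_{k+j}$ both occur, with $0<j\le L$, then $S_{k+j}-S_k$ is within $2\kappa\max(j,t_0)$ of $jv'$ and within $\psi(j)$ of $jv$. Hence
\[
4cj\le c\max(j,t_0)+\psi(j),
\]
so that $j\le j_0$ for some $j_0$ independent of $L$. At most $j_0+1$ of the events ${\cal B}_1,\ldots,{\cal B}_L$ can thus occur. Stationarity and Proposition~\ref{turn} give
\[
j_0+1\ge L\,\pi({\cal B}_0)\ge t_0\,\pi(G)\,q^{t_0}(3/2)^m,
\]
which is false for $m$ large.
\end{proof}

We now return to the walk started from a single site.

\begin{theorem}[Sub-Ballisticity]\label{TheoMain}
For $b\in\R$ and $\eps>0$ there is a constant $K$ such that, for every Laplacian-$b$ walk in a set $\Lambda\subset\Z^2$ and every $n\ge1$,
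\[
\P\left(|\gamma_n|\ge\eps n,\ {\rm dist}(\gamma[0,n],\Z^2\setminus\Lambda)\ge K\right)\le Ke^{-n/K}.
\]
\end{theorem}
\begin{proof}
Let $\eps\le1$ and $c=\eps/6$. It is enough to treat the event $\gamma_n\cdot e\ge4cn$ for each of the four lattice directions $e$. Say that the time $k$ is {\em marked} if
\[
(\gamma_k-\gamma_j)\cdot e\ge2c(k-j)\quad\text{ for all }j\le k.
\]
The sequence $(\gamma_k\cdot e-2ck)$ has increments at most $1$. On the event considered, at least $2cn$ of the times $1,\ldots,n$ are therefore marked.

A {\em pattern} $F$ prescribes the steps and the marks at the last $i$ times, for some $i$. Let $F_k$ be the indicator that it is seen at time $k$. For a pattern $F$ and a step $s$,
\[
\sum_{k<n}F_k\left({\bf 1}_{\{\gamma_{k+1}-\gamma_k=s\}}-p_{g_k}(s)\right),
\]
stopped with the walk, is a martingale with increments bounded by $1$. We list these martingales as $M^1,M^2,\ldots$ We claim that there is an integer $m=m(b,\eps)$ such that, for every walk and every possible trajectory,
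\[
n\ge m,\quad\gamma_n\cdot e\ge4cn,\quad{\rm dist}(\gamma[0,n],\Z^2\setminus\Lambda)\ge m\quad\Longrightarrow\quad\max_{l\le m}|M_n^l|\ge n/m.
\]
By Azuma's inequality the last event has probability at most $2m\exp(-n/(2m^2))$, so the claim implies the theorem.

If the claim is false, choose a counterexample for each $m$, and view its steps and marks from a uniform time of $\{1,\ldots,n\}$. Along a subsequence, the laws converge to a stationary law $\mu$ on two-sided sequences. Under $\mu$, time $0$ is marked with probability at least $2c$. The path is self-avoiding and infinite in both directions, so all its finite pieces are untrapped.

Let $F$ be a pattern with a mark $i$ steps before the present. Whenever it is seen, in a finite trajectory or under $\mu$, we have $x_j\cdot e\le i-2c(j-i)$ for $j\ge i$. The path is then $(c,N)$-directed for all $N\ge8i/c^2$. Fix $N$ large. For $k\ge2N/c$ and $m$ large, Proposition~\ref{mem} shows that $p_{g_k}(s)$ is within $C/\sqrt N$ of $p_W(s)$, where $W$ consists of the last $N$ steps. By~\eqref{var} the same is true of $p(\omega,s)$. Letting $m$ and then $N$ go to infinity, we obtain
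\[
\E_\mu\left(F_0\left({\bf 1}_{\{\xi_1=s\}}-p(\omega,s)\right)\right)=0.
\]
Thus, on the event that some time $k\le0$ is marked, the conditional law of $\xi_1$ given the past steps and marks is $p(\omega,\cdot)$.

Invariant events are measurable with respect to the past, up to null sets. This property therefore holds for almost every ergodic component of $\mu$. Choose such a component in which the marks have a positive density. Its velocity satisfies $v\cdot e\ge2c$, so the law of its steps is a ballistic state. This contradicts Theorem~\ref{TheoNo}, and the claim is proved.
\end{proof}

\begin{corollary}\label{Cor}
Let $b\in\R$. For the walk~\eqref{rule} in the whole plane, $|\gamma_n|/n\to0$ almost surely. For the walk from $0$ with target $x$, the number of steps divided by $|x|$ tends to infinity in probability as $|x|\to+\infty$.
\end{corollary}
\begin{proof}
The first statement follows from the Borel--Cantelli lemma. For the second one, fix $M$. If the walk first leaves $B(0,|x|/2)$ at a time $n\le M|x|$, then $n\ge|x|/2$ and $|\gamma_n|\ge n/(2M)$, and the walk is still far from $x$. It remains to sum the bound of Theorem~\ref{TheoMain} over these values of $n$.
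\end{proof}

\appendix
\section{Proof of the Boundary Harnack Estimate}\label{App}
In the half-plane, a harmonic function vanishing on the real axis has an expansion $a_1Y+a_2XY+\cdots$. The ratio of two such functions is thus Lipschitz in $\varphi$, and the neighbors of the tip satisfy $|\varphi|\le C/\sqrt R$. We transfer this argument to the lattice one scale at a time. Throughout the appendix $R$ is large, and ``walk'' means simple random walk.

\subsection{Conformal Estimates}
Let $d(z)$ be the distance from $z$ to the arc $W$, and $d_r=d(\varphi^{-1}(\ii r))$. On $U_{1/2}$, $Y$ is comparable to the Green function of $D$ with pole at infinity. The estimates of Koebe, Harnack and Beurling, see Pommerenke~\cite{Pom}, give on this set
\begin{equation}\label{K1}
|\varphi'|\ge\frac{Y}{8d},\qquad|\varphi^{(k)}|\le\frac{CY}{d^k}\quad(1\le k\le4),\qquad d\ge\frac{Y^2R}{C}.
\end{equation}
The image of an edge issued from a site $z\in U_{1/2}$ has diameter at most $CY(z)/d(z)$. This follows from~\eqref{K1} if the edge does not end on $W$. If it does, then $D$ is a sector near the endpoint, so that along the edge the Green function is at most $C\sqrt d$ times its value at $z$, and the bound on $\varphi'$ can again be integrated. The same argument shows that a neighbor $y\notin W$ of the tip satisfies
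\begin{equation}\label{K2}
|\varphi(y)|\le CY(y)\le C^2/\sqrt R.
\end{equation}

From now on $r\le1/20$. By~\eqref{K1}, $\log d$ is $8$-Lipschitz for the hyperbolic metric of the half-plane. Hence, for $z\in U_{4r}$,
\begin{equation}\label{K3}
d(z)\ge(Y(z)/r)^8d_r/C,\qquad|z-\varphi^{-1}(\ii r)|\le C(r/Y(z))^8d_r.
\end{equation}
Two consequences will be used when $d_r$ is large.
\begin{itemize}
\item {\em Edges are short}: the image of an edge issued from a site of $U_{4r}$ has diameter at most $Crd_r^{-1/8}$.
\item {\em Sites are dense}: each point of $\varphi(U_{2r})$ is within $Crd_r^{-1/8}$ of the image of a site.
\end{itemize}

\begin{lemma}\label{exit}
There is $\alpha\in(0,1/2]$ such that, for a site $z\in U_{1/4}$ and $t\le1/4$, the walk from $z$ visits a site with $|\varphi-\varphi(z)|\ge t$ before hitting $W$ with probability at most $C(Y(z)/t)^\alpha$.
\end{lemma}
\begin{proof}
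Set $\chi=-\ii(\varphi-X(z))$ and $F={\rm Re}(\chi^\alpha)+Y^\alpha$. Since ${\rm Re}\,\chi=Y>0$, we have $|\chi|^\alpha/2\le F\le2|\chi|^\alpha$. By~\eqref{K1}, the derivatives of $F$ of order $1\le k\le4$ are bounded by $C\alpha Y^\alpha/d^k$, and $\Delta F\le-\alpha Y^\alpha/(128d^2)$. Taylor's formula shows that $F$ is superharmonic for the walk at the sites with $d\ge d^\circ$, where $d^\circ$ does not depend on $\alpha$.

There is an integer $m$ such that, from any other site, the walk hits $W$ within $m$ steps with probability at least $4^{-m}$. A step outside $W$ multiplies $F$ by at most $e^{C\alpha}$ and $|\chi|$ by at most $C$. Choose $\alpha$ such that $e^{Cm\alpha}(1-4^{-m})\le1$. Observe the walk after one step when $d\ge d^\circ$ and after $m$ steps otherwise, and set $F=0$ once $W$ has been hit. The observed values of $F$ form a supermartingale.

We stop it at the first observation with $|\chi|\ge t/C'$. We may assume that $Y(z)<t/C'$, and we take $C'$ so large that $|\chi|<t/2$ up to that time. The event of the lemma requires this observation to occur before $W$ is hit, and the optional stopping theorem gives the bound.
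\end{proof}

\begin{lemma}[Crossings]\label{cross}
Assume that $d_r$ is large.
\begin{enumerate}
\item[a)] If $g\ge0$ is harmonic in $U_{3r}$, then $\|g\|_{r/2}\le Cg(z_r)$.
\item[b)] There is a connected set $\Sigma$ of sites of $U_{2r}$, containing $z_r$, which meets every lattice path avoiding $W$ from $U_{r/2}$ to the complement of $U_{2r}$. Its size is bounded in terms of an upper bound on $d_r$.
\end{enumerate}
\end{lemma}
\begin{proof}
A {\em right trajectory} is a trajectory of the walk, stopped on $W$, whose image lies in $\{r/2<|\zeta|<2r\}$ and ends on the positive real axis. Left trajectories are defined with the negative axis. Fix $\sigma$ small. Since edges are short, Lemma~\ref{exit} shows that the walk from a site closest to $\varphi^{-1}(r+\ii\sigma r)$ is a right trajectory with probability at least $1/2$. By the Harnack inequality along a bounded chain of discs, this probability is at least $1/C$ from $z_r$. The same is true of left trajectories.

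The union of a left and a right trajectory from $z_r$ meets every path as in~b). By recurrence, there are such trajectories with lengths bounded in terms of $d_r$. Their sites outside $W$ form the set $\Sigma$.

Let $M=\|g\|_{r/2}>0$. By the maximum principle, there is a path as in~b) on which $g\ge M$. It is met by all right trajectories from $z_r$ or by all left ones. Optional stopping gives $g(z_r)\ge M/C$.
\end{proof}

\begin{lemma}[Approximation]\label{approx}
Assume that $d_r$ is large, and set $\alpha'=\alpha/52$. If $h$ is harmonic in $U_{2r}$ and $\|h\|_{2r}\le1$, there is a harmonic function $H$ on the disc $\{|\zeta|<r\}$, odd with respect to the real axis, such that $|H|\le1$ and
\[
\|h-H\circ\varphi\|_r\le Cd_r^{-\alpha'}.
\]
If $h\ge0$, then $H\ge0$ on the upper half-disc.
\end{lemma}
\begin{proof}
Let $\sigma=d_r^{-1/52}$. Lemma~\ref{exit} with $t=r/4$ gives $|h|\le C(Y/r)^\alpha$ on $U_{3r/2}$. On $U_{5r/4}\cap\{Y\ge\sigma r\}$ the distance $d$ is large by~\eqref{K3}, and we extend $h$ there by bilinear interpolation. By the gradient estimate and~\eqref{K1}, the gradient of $h\circ\varphi^{-1}$ is at most $C(Y/r)^\alpha/Y$. On this set, $h\circ\varphi^{-1}$ is thus $\alpha$-H\"older with constant $Cr^{-\alpha}$.

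On the upper half-circle of radius $r$, multiply it by a Lipschitz cut-off which is $0$ for $Y\le\sigma r$ and $1$ for $Y\ge2\sigma r$. Let $H$ be the harmonic extension of these values after odd reflection. It is $\alpha$-H\"older on the closed disc, with constant $Cr^{-\alpha}$. Hence $|h-H\circ\varphi|\le C\sigma^\alpha$ at the sites of $U_r$ which are not in
\[
V=\{|\varphi|<(1-\sigma)r,\ Y>3\sigma r\}.
\]
By~\eqref{K1} and~\eqref{K3}, $H\circ\varphi$ is harmonic and bounded by $1$ on a disc of radius $\sigma^9d_r/C$ around each site of $V$. Its discrete Laplacian there is at most $C(\sigma^9d_r)^{-4}$. By~\eqref{K3} again, the walk leaves $V$ after a mean time at most $C(\sigma^{-8}d_r)^2$. It does so at a site of $U_r$, because edges are short. On $V$ the error is therefore at most $C\sigma^\alpha+C\sigma^{-52}d_r^{-2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{BH}}
We will choose a constant $\theta\le1/8$, and then a constant $d^*$ which is large in terms of $\theta$. Until $\theta$ is fixed, constants which depend on it are written $C_\theta$. Set
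\[
r_j=\theta^j\rho,\qquad\delta_j=d_{r_j}^{-\alpha'},\qquad J=\min\{j:d_{r_j}<d^*\}.
\]
For $R$ large, $1\le J<+\infty$. By~\eqref{K3}, $d_r\ge\theta^8d^*/C$ for $r_J/2\le r\le4\rho$. The previous lemmas thus apply at all these scales, the numbers $\delta_0,\ldots,\delta_J$ are small, and $\delta_{j+1}\le C_\theta\delta_j$.

A neighbor $y\notin W$ of the tip belongs to $U_{r_J/2}$. Otherwise, by~\eqref{K2}, there would be some $j<J$ with $\theta r_j/2\le|\varphi(y)|\le r_j$. Since $d(y)=1$, Relations~\eqref{K2} and~\eqref{K3} would give $d_{r_j}\le C\theta^{-8}<d^*$.

\medskip\noindent
{\em The function $g$.} Lemma~\ref{cross} and the Harnack inequality show that, for $j\le J$, the three quantities $\|g\|_{2r_j}$, $g(z_{r_j})$ and $g(z_{r_j/2})$ are comparable. They are positive, since $g$ is positive at a neighbor of the tip. For $j=0$ this is the first assertion of the proposition.

Let $H_j$ be the approximation of $g$ at scale $r_j$ given by Lemma~\ref{approx}, and let $\lambda_j$ be its vertical derivative at $0$. As $H_j\ge0$ on the upper half-disc, it is comparable to $\lambda_jY$ on the upper half-disc of radius $3r_j/4$. The three quantities above are therefore comparable to $\lambda_jr_j$. The Taylor expansion of $H_j$ gives a number $m_j$, with $|m_j|\le C/r_j$, such that
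\begin{equation}\label{expg}
\|g/\lambda_j-Y-m_jXY\|_{2r_{j+1}}\le Cr_j(\theta^3+\delta_j).
\end{equation}
For $j<J$, the function $H_{j+1}-H_j$ is bounded by $C_\theta\delta_j\lambda_jr_j$ at the images of the sites of $U_{r_{j+1}}$. Since sites are dense, the same holds on the disc of radius $r_{j+1}/2$. Hence
\begin{equation}\label{lam}
\lambda_j\le(1+C_\theta\delta_j)\lambda_{j+1}.
\end{equation}

\medskip\noindent
{\em The function $h$.} For $j\le J$ we construct a function $h_j$, with $h-h_j$ a multiple of $g$, and numbers $A_j$, $B_j$ such that
\begin{equation}\label{exph}
\|h_j-A_jXY\|_{2r_j}\le B_jr_j^2.
\end{equation}
We start with $h_0=h$, $A_0=0$ and $B_0=\|h\|_{2\rho}/\rho^2$. Assume that~\eqref{exph} holds for some $j<J$, and set $E_j=\delta_j(|A_j|+B_j)$. Lemma~\ref{approx} gives an approximation $H$ of $h_j$ at scale $r_j$, with error at most $CE_jr_j^2$. Write $\zeta=X+\ii Y$. Since sites are dense, the odd harmonic function $H-A_jXY$ is bounded by $C(B_j+E_j)r_j^2$ on the disc of radius $r_j/2$. Hence, for $|\zeta|\le r_j/4$,
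\[
H-A_jXY=a_1Y+a_2XY+O\left((B_j+E_j)|\zeta|^3/r_j\right),
\]
with $|a_1|/r_j+|a_2|\le C(B_j+E_j)$. We set
\[
h_{j+1}=h_j-a_1g/\lambda_j,\qquad A_{j+1}=A_j+a_2-a_1m_j.
\]
By~\eqref{expg}, Relation~\eqref{exph} holds for $j+1$, with
\[
B_{j+1}=C_1\theta B_j+C_\theta E_j,\qquad|A_{j+1}|\le|A_j|+C_1B_j+C_1E_j,
\]
where $C_1\ge4$ does not depend on $\theta$. We now fix $\theta=1/(2C_1)$. The numbers $N_j=|A_j|+2C_1B_j$ then satisfy
\begin{equation}\label{Nj}
N_{j+1}\le(1+C_\theta\delta_j)N_j.
\end{equation}

\medskip\noindent
{\em The last scale.} Let $\Sigma$ be the set of Lemma~\ref{cross} for $r=r_J$. Its size is bounded, because $d_{r_J}<d^*$. It is connected and contains $z_{r_J}$, so $g\ge\lambda_Jr_J/C$ on $\Sigma$. By~\eqref{exph}, $|h_J|\le CN_Jr_J^2$ on $\Sigma$. The walk from a neighbor $y$ of the tip hits $\Sigma\cup W$ before leaving $U_{2r_J}$, so $g(y)$ and $h_J(y)$ are the means of $g$ and $h_J$ at the hitting point.

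In particular $g(y)>0$ if and only if $y$ is joined to $\Sigma$ outside $W$. The curve $\varphi^{-1}(\ii t)$, $r_J\le t<1$, goes to infinity at a large distance from $W$, so $\Sigma$ lies in the infinite component of $\Z^2\setminus W$. Conversely, any path from $y$ to infinity avoiding $W$ meets $\Sigma$. Thus $g(y)>0$ exactly when $y$ is admissible. In this case, by~\eqref{lam} and~\eqref{Nj},
\[
\frac{|h_J(y)|}{g(y)}\le C\frac{N_Jr_J}{\lambda_J}\le C\frac{\|h\|_{2\rho}}{g(z_\rho)}\prod_{j<J}\theta(1+C_\theta\delta_j)^2.
\]

It remains to bound the product. For $d^*$ large, each factor is at most $1$. Let $J_0$ be the first $j$ for which the lower bound $r_j^2R/C$ on $d_{r_j}$ given by~\eqref{K1} is less than $d^*$. Then $J_0\le J$ and $\theta^{J_0}\le C/(\rho\sqrt R)$. For $j<J_0$ we have $d_{r_j}\ge d^*\theta^{-2(J_0-1-j)}$, so the sum of the corresponding $\delta_j$ is bounded. The product is therefore at most $C/(\rho\sqrt R)$. Since $h/g-h_J/g$ is constant, Relation~\eqref{eqBH} follows. The proposition is proved.\qed

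\end{document}
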